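# Logarithmic corrections at the critical point of the four-dimensional Bose–Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bose–Hubbard model on $\mathbb Z^4$, for weak repulsion and in a range of high temperatures, as the chemical potential increases to its critical value. At distance $\varepsilon$ from criticality, we prove that the occupation of the zero mode diverges as $\varepsilon^{-1}|\log\varepsilon|^{2/5}$ and the compressibility as $|\log\varepsilon|^{1/5}$. The near-critical scaling limit is a massive complex free field. The quantum gas therefore has the exponents of the classical two-component $|\varphi|^4$ model, which differ from those of the ideal gas. The proof represents the Gibbs state exactly by a classical field, and treats all quantum corrections as an irrelevant initial condition for a rigorous renormalisation group map.

## 1. The model and main result

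The Bose–Hubbard model is the basic model of interacting bosons on a lattice. At positive temperature it is expected to undergo Bose–Einstein condensation in dimensions $d\ge3$. A long-standing prediction is that any repulsion changes the nature of this transition: quantum effects should be irrelevant at the critical point, and the exponents should be those of a classical spin system with $O(2)$ symmetry.

In this paper, we prove this prediction for the susceptibility and the compressibility in the upper critical dimension $d=4$, in an open region of temperatures and interaction strengths. The temperature and the interaction are held fixed throughout. The infinite-volume limit is taken first, and the critical point is approached afterwards.

### 1.1 Definition of the model

Fix a large integer $L$, and let $\Lambda=\Lambda_N=\mathbb Z^4/L^N\mathbb Z^4$, with nearest-neighbour Laplacian $\Delta$. Let $a_x,a_x^*$ be the annihilation and creation operators on the bosonic Fock space over $\ell^2(\Lambda)$. Set $n_x=a_x^*a_x$ and $\mathsf n=\sum_xn_x$. For $U>0$, the Hamiltonian is
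$$
H=\sum_{x,y\in\Lambda}(-\Delta)_{xy}\,a_x^*a_y+\frac U2\sum_{x\in\Lambda}n_x(n_x-1).
$$
For $\beta>0$ and $\mu\in\mathbb R$, the partition function and the Gibbs state are
$$
\Xi_N=\operatorname{Tr}e^{-\beta(H-\mu\mathsf n)},\qquad
\langle\,\cdot\,\rangle_{N,\mu}=\Xi_N^{-1}\operatorname{Tr}\big(\,\cdot\;e^{-\beta(H-\mu\mathsf n)}\big).
$$
The *susceptibility*, which is the expected number of particles with zero momentum, and the *density* are
$$
\chi_N(\mu)=\sum_{x\in\Lambda}\langle a_0^*a_x\rangle_{N,\mu},\qquad \rho_N(\mu)=\langle n_0\rangle_{N,\mu}.
$$
We write $\chi,\rho$ for their limits as $N\to\infty$, when these exist. The *compressibility* is $d\rho/d\mu$. The effective coupling constant is
$$
g=\frac{U}{2\beta}.
$$

### 1.2 The critical point

We do not assume that $\chi_N$ is monotone in $\mu$, and we define
$$
\mu_c=\sup\Big\{\mu:\ \sup_N\,\sup_{\mu'\le\mu}\chi_N(\mu')<\infty\Big\}.\tag{1.1}
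$$
The following standard bound shows that $\mu_c\ge0$.

**Lemma 1.1.** *If $\mu<0$, then $0\le\chi_N(\mu)\le(e^{-\beta\mu}-1)^{-1}$.*

*Proof.* In Ginibre's loop representation [Gi, FKSS2],
$$
\chi_N=\sum_{k\ge1}e^{k\beta\mu}\,E[\mathcal R(\omega)],
$$
where $\omega$ is a random walk with generator $\Delta$ and duration $k\beta$. The factor $\mathcal R(\omega)$ is the average, over the loop gas, of the Boltzmann weight for the interaction of $\omega$ with itself and with the loops. Since $U>0$, it lies in $[0,1]$. ∎

### 1.3 The main result

Let $\mathsf b=5/(8\pi^2)$ and $\mathsf G=(-\Delta_{\mathbb Z^4})^{-1}_{00}$. For $k\in2\pi\mathbb Z^4$, let $\hat a_k=|\Lambda|^{-1/2}\sum_xe^{-ik\cdot x/L^N}a_x$.

**Theorem 1.2.** *Let $L$ be sufficiently large. There are $g_*,\mathsf m_*>0$ such that the following holds whenever $g\le g_*$ and $\beta\le g^{64}$. The critical point obeys $\mu_c=4\mathsf Gg+O(g^2)$. The limits $\chi$ and $\rho$ exist and are continuously differentiable on $[0,\mu_c)$. There are constants $\mathsf A,\mathsf B,\mathsf Z$, each equal to $1+O(g)$, with the following properties.*

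*(i) As $\varepsilon\downarrow0$,*
$$
\chi(\mu_c-\varepsilon)\sim\frac{\mathsf A}{\beta\varepsilon}\,\big(\mathsf bg\log\varepsilon^{-1}\big)^{2/5}.
$$

*(ii) As $\varepsilon\downarrow0$,*
$$
\frac{d\rho}{d\mu}(\mu_c-\varepsilon)\sim\frac{\mathsf B}{U}\,\big(\mathsf bg\log\varepsilon^{-1}\big)^{1/5}.
$$

*(iii) Let $\mathsf m>\mathsf m_*$, and choose $\mu_N\uparrow\mu_c$ so that $\beta\chi(\mu_N)\sim\mathsf Z\,\mathsf m^{-2}L^{2N}$. Then for all $p\ge1$ and $k_i,l_i\in2\pi\mathbb Z^4$,*
$$
\lim_{N\to\infty}(\beta L^{-2N})^p\,\langle\hat a^*_{k_1}\cdots\hat a^*_{k_p}\hat a_{l_1}\cdots\hat a_{l_p}\rangle_{N,\mu_N}
=\sum_{\pi\in S_p}\prod_{i=1}^p\frac{\mathsf Z\,\mathbb 1_{k_i=l_{\pi(i)}}}{|k_i|^2+\mathsf m^2}.
$$

In terms of the temperature $T=1/\beta$, the hypothesis is
$$
(2/U)^{64/65}\le T\le 2g_*/U .
$$
This interval is nonempty for every small $U$. We have not optimised the exponent $64$.

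For the ideal gas, the powers of the logarithm in (i) and (ii) are $0$ and $1$. By (ii), the critical density $\rho_c=\lim_{\mu\uparrow\mu_c}\rho(\mu)$ is finite, and (i) then shows that $\chi$ is asymptotic to a multiple of $(\rho_c-\rho)^{-1}|\log(\rho_c-\rho)|^{3/5}$. Part (iii) identifies the length scale of the correlations as $\varepsilon^{-1/2}|\log\varepsilon|^{1/5}$.

The strategy comes from the work of Bauerschmidt, Slade and Wallace [BSW] on weakly self-avoiding walk with contact attraction. They leave the renormalisation group map unchanged, and put the attraction into the initial value $K_0$ of its contracting coordinate. Since $K_0$ then depends on the parameters that must be tuned, they find the critical point from a self-consistent equation. We treat the non-commutativity of the field operators in the same way. This requires two new ingredients.

1. In Sections 2–3, we write the quantum corrections as a polymer gas, and prove that its activity is small uniformly in the volume and in the size of the field. Large fields are controlled by a shift of an auxiliary Brownian motion, chosen site by site according to the field.
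2. In Section 4, we construct the critical trajectory. The flow theorem in [BSW] concerns a supersymmetric model, so we work directly from the single-step theorem for two-component fields. One contraction argument handles both the flow and the dependence of $K_0$ on the parameters.

Section 5 completes the proof. The way we differentiate the flow, and extract exponents from it, follows [BBS1]. The renormalisation group results that we use without proof are collected in Section 4.1.

### 1.4 Critical exponents and Bose–Einstein condensation

For the prediction that the transition is classical, see [FWGF, BBHLV], and for a recent experimental test with lattice bosons see [P]. For classical $n$-component spins in $d=4$, the logarithmic exponents $\frac{n+2}{n+8}$ and $\frac{4-n}{n+8}$ were predicted in [LK, WR]. The first was proved for the weakly coupled one-component model in [HT], and both were proved for weakly coupled $|\varphi|^4$ models in [BBS1]. Theorem 1.2 gives their values at $n=2$.

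Condensation of hard-core lattice bosons at half filling follows from reflection positivity [DLS, KLS]. A recent preprint [O] establishes condensation at low positive temperature for the dilute hard-sphere gas in three dimensions. These results concern the ordered phase. The programme of Balaban, Feldman, Knörrer and Trubowitz is also directed at that phase, and includes a representation of the partition function by a classical field [BFKT].

Another line of work derives classical field theories as limits of Bose gases [LNR, FKSS1, NZZ]. The closest to our setting is [FKSS2], which treats lattice gases, including in infinite volume for sufficiently small interaction. In these results the quantum corrections are sent to zero in a finite volume or away from the critical point, so they do not determine exponents at fixed $\beta$ and $U$. We know of no earlier determination of critical exponents at positive temperature for a Bose gas with short-range interaction in any dimension $d\le4$.

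Our result does not cover $d=3$, temperatures outside the stated range, or the phase $\mu>\mu_c$.

*Conventions.* Constants $C$, and those in $O(\cdot)$, may depend on $L$ and on the constant $C_{\mathcal D}$ of Section 4.1. They do not depend on $g$, $\beta$, the mass, the scale, the polymer or the volume. We always assume that $g$ is small and $\beta\le g^{64}$.

## 2. Integral representation

### 2.1 Coherent states

For $X\subset\Lambda$, define an operator on the Fock space over $\ell^2(X)$ by
$$
H_X=(8-\mu)\sum_{x\in X}n_x-\sum_{x,y\in X:\,x\sim y}a_x^*a_y+\frac U2\sum_{x\in X}n_x(n_x-1).
$$
The second sum is over ordered pairs, so $H_\Lambda=H-\mu\mathsf n$. For $\phi\in\mathbb C^X$, let $|\phi\rangle$ be the normalised coherent state with $a_x|\phi\rangle=\beta^{-1/2}\phi_x|\phi\rangle$. Define
$$
Q_X(\phi)=\langle\phi|e^{-\beta H_X}|\phi\rangle>0,\qquad Q_\varnothing=1.
$$
Since $H_X$ commutes with the particle number and dominates it up to a constant, $Q_X$ has Gaussian decay.

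The coherent states resolve the identity, so $\Xi_N=(\pi\beta)^{-|\Lambda|}\int Q_\Lambda\,d\phi$. Let $\mathbf E$ be expectation for the probability density proportional to $Q_\Lambda$. By cyclicity of the trace,
$$
\langle a_{x_1}\cdots a_{x_p}a^*_{y_1}\cdots a^*_{y_p}\rangle_{N,\mu}
=\beta^{-p}\,\mathbf E\big[\phi_{x_1}\cdots\phi_{x_p}\bar\phi_{y_1}\cdots\bar\phi_{y_p}\big].\tag{2.1}
$$
The operator $H_X$ conserves particle number and is real in the occupation basis. Hence $Q_X$ is invariant under phase rotations and under complex conjugation, that is, under $O(2)$.

### 2.2 Random walk representation

We next represent the interaction by an imaginary white noise in time, a form of the Hubbard–Stratonovich transformation also used in [FKSS1]. We include arbitrary shifts $A_x\ge0$. Let $(B_x)_{x\in X}$ be independent standard Brownian motions, with expectation $\mathbb E$. Set $\lambda=\mu-8+g\beta$ and
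$$
\Theta_x(s)=(\lambda-A_x)s+i\sqrt{2g}\,B_x(s),\qquad
\Gamma_x=\exp\Big(\frac{A_x^2}{4g}-\frac{iA_x}{\sqrt{2g}}B_x(1)\Big).
$$
For any complex step function $f$ on $[0,1]$, a Gaussian computation gives
$$
\mathbb E\Big[\Gamma_x\,e^{\int_0^1f\,d\Theta_x}\Big]=\exp\int_0^1(\lambda f-gf^2)\,ds.\tag{2.2}
$$
For a nearest-neighbour path $\omega=(x_0,\dots,x_k)$ in $X$, with $k=|\omega|\ge0$, let
$$
D_\omega=\int_{0<s_1<\dots<s_k<1}\exp\Big(\beta\sum_{i=0}^k\big(\Theta_{x_i}(s_{i+1})-\Theta_{x_i}(s_i)\big)\Big)\,ds_1\cdots ds_k ,
$$
where $s_0=0$ and $s_{k+1}=1$. In particular, $D_{(x)}=e^{\beta\Theta_x(1)}$. For complex $|\mu|\le1$ we have $\operatorname{Re}\lambda<0$, and therefore $|D_\omega|\le1/k!$.

**Proposition 2.1.** *For $|\mu|\le1$ and every choice of the $A_x\geq 0$,*
$$
Q_X=\mathbb E\Big[\prod_{x\in X}\Gamma_x\,\exp\Big(-\beta^{-1}\sum_{x\in X}\bar\phi_x\phi_x+\sum_{\omega}\beta^{k-1}D_\omega\,\bar\phi_{x_0}\phi_{x_k}\Big)\Big].\tag{2.3}
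$$
*The identity extends to independent complex variables $\phi,\bar\phi$, and both sides are holomorphic in $(\phi,\bar\phi,\mu)$.*

*Proof.* Decomposition according to particle number gives
$$
Q_X=e^{-\beta^{-1}\sum_x\bar\phi_x\phi_x}\sum_{n\ge0}\frac{\beta^{-n}}{n!}\;\bar\phi^{\otimes n}\cdot e^{-\beta H_X^{(n)}}\phi^{\otimes n}.
$$
Since $\beta U/2=g\beta^2$, on $\ell^2(X^n)$ we have
$$
-\beta H_X^{(n)}=\beta\sum_{i=1}^n\mathsf J_i+\sum_{x\in X}\big(\lambda\beta n_x-g(\beta n_x)^2\big),
$$
where $\mathsf J_i$ is the adjacency matrix of $X$ acting on particle $i$.

Expand the exponential in a Dyson series in the $\mathsf J_i$. Each particle follows a path, with a factor $\beta$ for each step and an integral over the jump times. The remaining weight is $\prod_x\exp\int_0^1(\lambda f_x-gf_x^2)\,ds$, where $f_x(s)$ is $\beta$ times the number of particles at $x$ at time $s$. After application of (2.2), this weight factorises over the particles, and the sum over $n$ gives the exponential in (2.3).

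The bound $|D_\omega|\le1/k!$ gives absolute and locally uniform convergence. This justifies the interchanges and proves holomorphy. ∎

### 2.3 Gaussian approximation

We remove the classical quadratic form from $Q_X$ by defining
$$
S_X=(8-\mu)\sum_{x\in X}\bar\phi_x\phi_x-\sum_{x,y\in X:\,x\sim y}\bar\phi_x\phi_y,\qquad F_X=e^{S_X}Q_X .
$$
Given $m^2>0$ and $z_0>-1$, introduce $\varphi\in(\mathbb R^2)^\Lambda$ and parameters $g_0,\nu_0$ by
$$
\phi=\sqrt{\tfrac{1+z_0}{2}}\,(\varphi^1+i\varphi^2),\qquad g_0=g(1+z_0)^2,\qquad \mu=-\frac{\nu_0+m^2}{1+z_0}.\tag{2.4}
$$
Let $q_x=\frac12\nu_0|\varphi_x|^2+\frac12z_0\,\varphi_x\cdot(-\Delta\varphi)_x$. Then
$$
Q_\Lambda=e^{-\frac12(\varphi,(-\Delta+m^2)\varphi)}Z_0,\qquad Z_0=F_\Lambda\prod_{x\in\Lambda}e^{-q_x}.
$$
Let $\mathsf C=(-\Delta+m^2)^{-1}$. Write $\mathbb E_{\mathsf C}\theta$ for convolution with the Gaussian measure of covariance $\mathsf C$, and set $Z_N=\mathbb E_{\mathsf C}\theta Z_0$. Completing the square gives
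$$
\Xi_N=c_NZ_N(0),\qquad \mathbf E\,e^{(f,\varphi)}=e^{\frac12(f,\mathsf Cf)}\,\frac{Z_N(\mathsf Cf)}{Z_N(0)},\tag{2.5}
$$
where $c_N$ does not depend on $\nu_0$.

Let $\mathbf 1$ be the constant field $(1,0)$, so that $\mathsf C\mathbf 1=m^{-2}\mathbf 1$. By (2.1), (2.5) and $O(2)$ invariance,
$$
\beta(\chi_N+1)=(1+z_0)\Big(\frac1{m^2}+\frac{D^2Z_N(0;\mathbf 1,\mathbf 1)}{m^4\,|\Lambda|\,Z_N(0)}\Big).\tag{2.6}
$$

## 3. Initial coordinates for the renormalisation group

### 3.1 Polymer representation

In the classical limit, $F_X$ becomes $\prod_{x\in X}e^{-g(\bar\phi_x\phi_x)^2}$. We measure the deviation from this product by
$$
J(X)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}\,F_Y\prod_{x\in X\setminus Y}e^{-g(\bar\phi_x\phi_x)^2}.\tag{3.1}
$$
With the substitution (2.4), define
$$
V_{0,x}=\tfrac14g_0|\varphi_x|^4+q_x,\qquad I_0(X)=\prod_{x\in X}e^{-V_{0,x}},\qquad K_0(X)=J(X)\prod_{x\in X}e^{-q_x}.
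$$
These definitions also make sense for $m^2=0$. Since $\sum_{X\supset Y}(-1)^{|X\setminus Y|}=\mathbb 1_{Y=\Lambda}$,
$$
Z_0=\sum_{X\subset\Lambda}I_0(\Lambda\setminus X)K_0(X)=:(I_0\circ K_0)(\Lambda).\tag{3.2}
$$

If no edge joins the disjoint sets $X_1$ and $X_2$, then $F_{X_1\cup X_2}=F_{X_1}F_{X_2}$. Therefore $K_0$ factorises over connected components. Also, $K_0(X)$ is real, $O(2)$ invariant and covariant under lattice symmetries, and it depends only on the field on $X$ and its neighbours.

Finally, $K_0(X)$ is determined by the graph near $X$, so it is the same on any two tori into which that neighbourhood embeds. This is the consistency property called $(\mathbb Z^d)$ in [BS2].

### 3.2 Bound on the quantum corrections

The next proposition is the main estimate on the quantum model. It gives a small factor for every site of $X$, whatever the size of the field.

**Proposition 3.1.** *Fix $\kappa>0$, and let $g$ be small depending on $\kappa$. Let $\phi^\circ\in\mathbb C^X$ and $t_x=|\phi_x^\circ|^2$. Suppose that the complex variables $\mu,\phi,\bar\phi$ satisfy $|\mu|\le1$ and*
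$$
|\phi_x-\phi_x^\circ|,\ |\bar\phi_x-\overline{\phi_x^\circ}|\le(1+t_x^{1/2})^{-1}\qquad(x\in X).\tag{3.3}
$$
*Then, with $C_\kappa$ depending only on $\kappa$,*
$$
|J(X)|\le\prod_{x\in X}C_\kappa\,g^{21}e^{-\kappa gt_x}.
$$

*Proof.* Call $x\in X$ *large* if $t_x>100/g$, and *small* otherwise. We use Proposition 2.1 with $A_x=100$ at large sites and $A_x=0$ at small sites. By (3.3),
$$
|\bar\phi_x\phi_x-t_x|\le3,\qquad |\phi_x|,\,|\bar\phi_x|\le1+t_x^{1/2}.\tag{3.4}
$$

*Step 1: interpolation.* For a path $\omega=(x_0,\dots,x_k)$ in $X$, define
$$
\xi_\omega=\bar\phi_{x_0}\phi_{x_k}\times\begin{cases}
\beta^{-1}\big(e^{\beta\Theta_{x_0}(1)}-1\big)-\Theta_{x_0}(1)+g\beta&(k=0),\\
D_\omega-1&(k=1),\\
\beta^{k-1}D_\omega&(k\ge2).
\end{cases}
$$
For $\sigma\in\mathbb C^X$, let $\sigma^\omega=\sigma_{x_0}\cdots\sigma_{x_k}$, and let
$$
\Psi(\sigma)=\mathbb E\Big[\prod_{x\in X}\Gamma_x\,\exp\Big(\sum_{x\in X}\bar\phi_x\phi_x\big(\Theta_x(1)-\lambda\big)+\sum_\omega\sigma^\omega\xi_\omega\Big)\Big].\tag{3.5}
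$$
When $\sigma=\mathbb 1_Y$, the sites outside $Y$ decouple, and each contributes $e^{-g(\bar\phi_x\phi_x)^2}$ by (2.2). The sites in $Y$ contribute $F_Y$, by (2.3) and the relation $8-\mu=g\beta-\lambda$. Thus
$$
J(X)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}\Psi(\mathbb 1_Y).\tag{3.6}
$$

*Step 2: bound on $\Psi$.* Let $R=g^{-21}$, so that $R^3\beta\le g$. Let $X'$ consist of the sites of $X$ that are neither large nor adjacent to a large site. We claim that
$$
|\Psi(\sigma)|\le C^{|X|}\prod_{x\text{ large}}e^{-25t_x}\tag{3.7}
$$
whenever $|\sigma_x|\le R$ on $X'$ and $\sigma_x\in\{0,1\}$ on $X\setminus X'$.

Let $M_x=1+\sqrt g\max_{s\le1}|B_x(s)|$, so that $|\Theta_x(s)|\le CM_x$. For $\operatorname{Re}u\le0$ we have $|e^u-1|\le|u|$ and $|e^u-1-u|\le\frac12|u|^2$. In particular, for a one-step path,
$$
|D_\omega-1|\le\min\{2,\ C\beta(M_{x_0}+M_{x_1})\}.
$$
We bound the real part of the exponent in (3.5) by dividing its terms into four classes.

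(a) *Single-site terms at a small site $x$.* Here $\Theta_x(1)-\lambda$ is purely imaginary. By (3.4), the first term has real part at most $CM_x$. Also, $|\sigma_x\xi_{(x)}|\le CRg^{-1}\beta M_x^2\le CM_x^2$.

(b) *Paths with $k\ge1$ and both endpoints small.* A one-step path contributes at most
$$
CR^2g^{-1}\beta(M_{x_0}+M_{x_1})\le C(M_{x_0}+M_{x_1}).
$$
The longer paths from a given site contribute in total at most
$$
Cg^{-1}\sum_{k\ge2}\frac{8^kR^{k+1}\beta^{k-1}}{k!}\le Cg^{-1}R^3\beta\le C.
$$

(c) *Single-site terms at a large site $x$.* Their sum is $\bar\phi_x\phi_xE_x$, where
$$
E_x=\Theta_x(1)-\lambda\quad(\sigma_x=0),\qquad
E_x=\beta^{-1}\big(e^{\beta\Theta_x(1)}-1\big)-\lambda+g\beta\quad(\sigma_x=1).
$$
In both cases $|E_x|\le CM_x$. Since $|e^{\beta\Theta_x(1)}|=e^{\beta(\operatorname{Re}\lambda-100)}$, in both cases we also have $\operatorname{Re}E_x\le-100+C\beta\le-99$. By (3.4), the contribution is at most $-99t_x+CM_x$.

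(d) *Paths with $k\ge1$ and a large endpoint.* Assign each such path to an endpoint $x$ at which $t_x$ is greatest. This endpoint is large. At most $16$ one-step paths are assigned to $x$. They avoid $X'$, so $|\sigma^\omega|\le1$, and each contributes at most $2(1+t_x^{1/2})^2\le3t_x$. As in (b), the longer paths contribute in total at most $CR^3\beta t_x\le t_x$.

It remains to include the factors $\Gamma_x$. At a small site, $\Gamma_x=1$. At a large site, $|\Gamma_x|=e^{2500/g}\le e^{25t_x}$. Since $25-99+48+1=-25$, the integrand in (3.5) has modulus at most
$$
e^{C\sum_xM_x^2}\prod_{x\text{ large}}e^{-25t_x}.
$$
The $M_x$ are independent, and $\mathbb Ee^{CM_x^2}$ is bounded uniformly for small $g$. This proves (3.7). By dominated convergence, $\Psi$ is holomorphic in $(\sigma_x)_{x\in X'}$ in the polydisc, and continuous on its closure.

*Step 3: Cauchy estimate.* The right-hand side of (3.6) is obtained by taking the difference between $\sigma_x=1$ and $\sigma_x=0$ in each variable. For $x\in X'$, we use
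$$
f(1)-f(0)=\frac1{2\pi i}\oint_{|\sigma|=R}\frac{f(\sigma)}{\sigma(\sigma-1)}\,d\sigma
$$
to gain a factor $(R-1)^{-1}$. For the other sites we use the triangle inequality. This gives
$$
|J(X)|\le C^{|X|}R^{-|X'|}\prod_{x\text{ large}}e^{-25t_x}.
$$
Each large site $x$ excludes at most nine sites from $X'$, and $R^9\le e^{100/g}\le e^{t_x}$. Hence
$$
|J(X)|\le(C/R)^{|X|}\prod_{x\text{ large}}e^{-24t_x}.
$$
We have $\kappa gt_x\le100\kappa$ at small sites and $\kappa gt_x\le24t_x$ at large sites, and the result follows. ∎

### 3.3 Norm and smoothness of $K_0$

We recall the scale-$0$ norm of [BS2, BBS1], with $p_{\mathcal N}=10$ derivatives; see also [BSW, Section 4]. For connected $X$, meaning connected by steps of unit $\ell^\infty$ length,
$$
\|K\|_{\mathcal W_0}=\sup_{X,\varphi}\,g^{-a(|X|-16)_+}\max\bigg\{\frac{\|K(X)\|_{T_\varphi(\ell_0)}}{G_0(X,\varphi)},\ g^{9/4}\,\frac{\|K(X)\|_{T_\varphi(h_0)}}{\tilde G_0^{\mathsf t}(X,\varphi)}\bigg\}.
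$$
Here $a,\mathsf t\in(0,1]$ and $\ell_0$ are constants, and $h_0=k_0g^{-1/4}$ with $k_0$ a small constant. We need only two facts about these objects. First, the definition of the $T_\varphi$ seminorm gives
$$
\|F\|_{T_\varphi(\mathfrak h)}\le\sum_{k=0}^{10}\frac{\mathfrak h^k}{k!}\sum_{y_1,\dots,y_k}\Big|\frac{\partial^kF}{\partial\varphi_{y_1}\cdots\partial\varphi_{y_k}}\Big|,\tag{3.8}
$$
where each $y_i$ specifies a site and a component.

Second, the regulators are
$$
G_0(X,\varphi)=\prod_{x\in X}e^{\|\varphi\|_{\Phi_x}^2},\qquad \tilde G_0(X,\varphi)=\prod_{x\in X}e^{\frac12\|\varphi\|^2_{\tilde\Phi_x}} .
$$
Both local seminorms dominate $\ell_0^{-1}$ times the uniform distance, near $x$, from $\varphi$ to the affine functions. The Laplacian annihilates affine functions, so there is a $c>0$ such that
$$
G_0(X,\varphi),\ \tilde G_0^{\mathsf t}(X,\varphi)\ \ge\ \exp\Big(c\sum_{x\in X}|\Delta\varphi_x|^2\Big).\tag{3.9}
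$$

**Proposition 3.2.** *For $m^2\in[0,\frac14]$ and $|\nu_0|,|z_0|\le C_{\mathcal D}g$, the map $(m^2,\nu_0,z_0)\mapsto K_0\in\mathcal W_0$ is $C^2$. The map and its partial derivatives of order at most two have norm at most $g^5$, on every torus.*

*Proof.* Fix a nonempty $X$, real parameters and a real field $\varphi$. Let $\phi^\circ$ be given by (2.4), so that $t_x\ge\frac13|\varphi_x|^2$. Set
$$
\Sigma=1+\sum_{x\in X}\big(|\varphi_x|^2+|\Delta\varphi_x|^2\big).
$$
The function $K_0(X)$ depends on the three parameters and on at most $18|X|$ field variables. Move each of these by a complex number of modulus at most $c_1/\Sigma$, where $c_1$ is a small constant. Then (3.3) and $|\mu|\le1$ hold, and
$$
|q_x|\le C_{\mathcal D}\,g\big(|\varphi_x|^2+|\Delta\varphi_x|^2\big)+C .
$$

Apply Proposition 3.1 with $\kappa=3(C_{\mathcal D}+1)$. By Cauchy's estimate and the inequality $\Sigma^{13}\le Cg^{-13}e^{g\Sigma}$, every partial derivative of $K_0(X)$ of total order at most $13$ is bounded by
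$$
g^{-13}(Cg^{21})^{|X|}\exp\Big((C_{\mathcal D}+1)\,g\sum_{x\in X}|\Delta\varphi_x|^2\Big).
$$
By (3.9), the exponential is bounded by either regulator. Since $\ell_0,h_0\le g^{-1/4}$, the use of (3.8) costs a further factor at most $C|X|^{10}g^{-5/2}$.

Thus $K_0(X)$ and its derivatives of order at most three in the parameters have $T_\varphi$ seminorm at most the regulator times
$$
g^{-31/2}(Cg^{21})^{|X|}\le g^{5|X|}.
$$
This gives the norm bounds. The bound on third derivatives and Taylor's theorem show that the map is $C^2$ with values in $\mathcal W_0$. ∎

## 4. Existence of critical parameters

### 4.1 Renormalisation group map

The results in this subsection are quoted, for $n=2$, from [BBS1, Sections 2–3], which rests on [BBS2, BS1, BS2].

There is a finite-range decomposition $(-\Delta_{\mathbb Z^4}+m^2)^{-1}=\sum_{j\ge1}\mathsf C_j$. On the torus, $\mathsf C=\mathsf C_1+\dots+\mathsf C_{N-1}+\mathsf C_{N,N}$, and the last step uses $\mathsf C_{N,N}$ in place of $\mathsf C_N$. Let $w_j=\sum_{l\le j}\mathsf C_l(0,\cdot)$. Let $j_m=\lfloor\log_Lm^{-1}\rfloor$ be the mass scale, with $j_m=\infty$ if $m=0$. Define
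$$
b_j=10\big(\|w_{j+1}\|_2^2-\|w_j\|_2^2\big),\qquad
\vartheta_j=2^{-(j-j_m)_+},\qquad
\tilde g_j=\Big(g^{-1}+\sum_{l<j}b_l\Big)^{-1}.
$$
The $b_j$ are nonnegative, continuous in $m^2$, and $O(\vartheta_j)$. They are bounded below for all but a bounded number of $j\le j_m$. Their sum is ten times the bubble diagram, so
$$
\tilde g_\infty^{-1}\sim\mathsf b\log m^{-2}\qquad(m^2\downarrow0).\tag{4.1}
$$
It follows that $\tilde g_j\asymp(g^{-1}+j\wedge j_m)^{-1}$ and $\tilde g_{j+1}/\tilde g_j=1+O(g)$. Hence, for each $p>1$,
$$
\sum_{l\ge j}\vartheta_l\tilde g_l^{\,p}=O(\vartheta_j\tilde g_j^{\,p-1}),\qquad
\sum_{l<j}\vartheta_l\tilde g_l=O(|\log\tilde g_j|),\qquad
\vartheta_j\tilde g_j=O\Big(\frac1{j+1}\Big).\tag{4.2}
$$

At scale $j$, a *polymer* is a union of blocks of side $L^j$. We identify the polynomial
$$
\tfrac14\hat g|\varphi_x|^4+\tfrac12\hat z\,\varphi_x\cdot(-\Delta\varphi)_x+\tfrac12\nu|\varphi_x|^2
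$$
with the vector $V=(\hat g,\hat z,\hat r)$, where $\hat r=L^{2j}\nu$. The interaction $I_j(V,X)$ is the product, over the blocks $B$ of $X$, of $e^{-V(B)}(1+W_j(V,B))$. Here $W_j$ is an explicit quadratic form in $V$, and $W_0=0$.

The coordinate $K$ is a function on polymers with the factorisation, locality and symmetry properties listed in Section 3.1. It is measured in a norm $\mathcal W_j$ defined using $m^2$ and $\tilde g_j$. The product $I_j\circ K$ is defined as in (3.2), with the sum over scale-$j$ polymers. The domain $\mathbb D_j$ consists of the pairs $(V,K)$ with
$$
C_{\mathcal D}^{-1}\tilde g_j<\hat g<C_{\mathcal D}\tilde g_j,\qquad |\hat z|,|\hat r|<C_{\mathcal D}\tilde g_j,\qquad \|K\|_{\mathcal W_j}<\alpha\vartheta_j\tilde g_j^3 .
$$

Part (a) of the next theorem is [BBS1, Theorem 3.5] together with the bounds on the perturbative map. It applies for any sequence $\tilde g_j$ whose consecutive ratios lie in $[\frac12,2]$. Part (b) is from [BBS1, Section 3] and [BBS2], part (c) is from [BS2, Section 1.8], and the bound on $W_N$ in (d) is from [BS1].

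**Theorem 4.1.** *Let $L$ and $C_{\mathcal D}$ be sufficiently large. There are $\alpha>0$ and $\delta\in(0,\frac14]$ such that the following holds for small $g$, for $m^2\in[0,\delta]$ and for $0\le j<N$, provided that $m^2\ge\delta L^{-2(N-1)}$ when $j=N-1$. There is a smooth map $(V,K)\mapsto(\delta u_+,V_+,K_+)$ on $\mathbb D_j$ such that*
$$
\mathbb E_{\mathsf C_{j+1}}\theta\,(I_j(V)\circ K)(\Lambda)=e^{-\delta u_+|\Lambda|}\,(I_{j+1}(V_+)\circ K_+)(\Lambda).
$$

*(a) We have*
$$
\big(V_+-(\hat g,\hat z,L^2\hat r),\ L^{4j}\delta u_+\big)=P_j(V)+R_+(V,K),
$$
*where $P_j$ is a polynomial of degree two, with $P_j(0)=0$ and with coefficients $O(\vartheta_j)$. Moreover, $\|K_+\|_{\mathcal W_{j+1}}<\alpha\vartheta_{j+1}\tilde g_{j+1}^3$, and for $p+q\le2$,*
$$
\|D_V^pR_+\|,\ \|D_V^pK_+\|=O(\vartheta_j\tilde g_j^{3-p}),\qquad \|D_V^pD_K^qR_+\|=O(\tilde g_j^{-p})\quad(q\ge1),
$$
$$
\|D_KK_+\|\le\tfrac1{16},\qquad \|D_VD_KK_+\|=O(\tilde g_j^{-1}),\qquad \|D_K^2K_+\|=O(\vartheta_j^{-1}\tilde g_j^{-5/2}).
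$$

*(b) There are maps $T_j$, each equal to the identity plus a quadratic map with bounded coefficients, with $T_0=\mathrm{id}$, such that for $j<N-1$ the variables $v_j=(g_j,z_j,r_j)=T_j(V_j)$ evolve by*
$$
\begin{aligned}
g_{j+1}&=g_j-b_jg_j^2+e_j^g,\\
z_{j+1}&=z_j-\theta_jg_j^2+e_j^z,\\
r_{j+1}&=L^2\big(1-\tfrac25b_jg_j\big)r_j+\eta_jg_j-\zeta_jg_j^2-\pi_jg_jz_j+e_j^r,
\end{aligned}\tag{4.3}
$$
*and $L^{4j}\delta u_{j+1}=p_j(v_j)+e_j^u$. Here $p_j$ is a polynomial of degree two, in which $r^2$ has coefficient $-b_j/20$, and $\eta_j=4L^{2(j+1)}\mathsf C_{j+1}(0,0)$. All of $\theta_j,\eta_j,\zeta_j,\pi_j$ and the coefficients of $p_j$ are $O(\vartheta_j)$. As functions of $(v,K)$, the remainders $e_j$ obey the bounds on $R_+$, and $K_+$ obeys the bounds in (a).*

*(c) Let $j<N-1$. If the family of $K$'s on the different tori has property $(\mathbb Z^d)$, then so does $K_+$, and $\delta u_+,V_+$ are independent of $N$. The maps above, and their derivatives evaluated in given directions, are jointly continuous in $(V,K)$, the directions and $m^2$, for $m^2$ near the value used to define the norms.*

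*(d) At scale $N$, the only nonempty polymer is $\Lambda$. Let*
$$
\|f\|_{\Phi_N}=\ell_0^{-1}L^N\max_{|\gamma|\le p_\Phi}L^{N|\gamma|}\|\nabla^\gamma f\|_\infty ,
$$
*with $p_\Phi$ a fixed integer. The associated seminorm $\|\cdot\|_{T_0}$ is submultiplicative, and $|D^kF(0;f,\dots,f)|\le k!\,\|F\|_{T_0}\|f\|_{\Phi_N}^k$ for $k\le10$. The polynomial $W_N$ has degree at most six in $\varphi$, and*
$$
\|V(\Lambda)\|_{T_0}=O(|V|),\qquad \|W_N(V)\|_{T_0}=O(\vartheta_N|V|^2),
$$
$$
\|K\|_{T_0}\le\|K\|_{\mathcal W_N},\qquad |K(f)|\le\|K\|_{\mathcal W_N}\,e^{\|f\|_{\Phi_N}^2}.
$$

The coefficient $-b_j/20$ can be checked on the purely quadratic initial condition $V_0=(0,0,\nu_0)$. To second order, this gives $v_j=(0,0,L^{2j}\nu_0)$ and $\sum_{l\le j}\delta u_l=\nu_0w_j(0)-\frac12\nu_0^2\|w_j\|_2^2$.

By (4.2), the leading-order trajectory
$$
\bar z_j=\sum_{l\ge j}\theta_l\tilde g_l^2,\qquad \bar r_j=-\sum_{l\ge j}L^{-2(l-j+1)}\eta_l\tilde g_l
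$$
is $O(\vartheta_j\tilde g_j)$. As in [BBS1], $C_{\mathcal D}$ is chosen large enough to accommodate this trajectory. We require that $|\bar z_j|,|\bar r_j|\le\frac14C_{\mathcal D}\tilde g_j$.

### 4.2 Critical parameters

Both $g_0$ and $K_0$ depend on the parameters that we must tune. The following proposition takes the place of the implicit function argument in [BSW]. Its proof uses the mixed boundary conditions of [BBS3]: $g_j$ and $K_j$ are propagated forwards, and $z_j$ and $r_j$ backwards.

**Proposition 4.2.** *There are continuous functions $\nu_0^c,z_0^c$ of $m^2\in[0,\delta]$ with the following property. With $(\nu_0,z_0)=(\nu_0^c,z_0^c)$, the flow started from the pair $(V_0,K_0)$ of Section 3.1 lies in $\mathbb D_j$ for all $j<N$, on every torus. The sequence $v_j$ is independent of $N$, and*
$$
g_j=\tilde g_j\big(1+O(\tilde g_j^{1/2})\big),\qquad z_j,\,r_j=O(\vartheta_j\tilde g_j).\tag{4.4}
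$$
*For fixed $N$, each of $v_j,K_j$ with $j<N$ is continuous in $m^2$.*

*Proof.* Let $\mathcal X$ be the set of sequences $y=(z_j,r_j)_{j\ge0}$ with $|z_j|,|r_j|\le\frac12C_{\mathcal D}\tilde g_j$. It is complete for the norm $\sup_j\max\{|z_j|,|r_j|\}/\tilde g_j$. Let $\mathcal Q_j$ be the box defined by these inequalities and $|g_j-\tilde g_j|\le\frac12\tilde g_j$. For small $g$, the image $T_j^{-1}\mathcal Q_j$ satisfies the conditions on $V$ in $\mathbb D_j$.

*Forward equations.* Given $y\in\mathcal X$, set $g_0=g(1+z_0)^2$ and $K_0=K_0(m^2,r_0,z_0)$. By Proposition 3.2, this initial condition lies in $\mathbb D_0$. Define $g_{j+1}$ and $K_{j+1}$ recursively, by the first equation of (4.3) and the map $K_+$, evaluated at $v_j=(g_j,z_j,r_j)$ and $K_j$. By Theorem 4.1(c), $g_{j+1}$ and $e_j$ can be computed on any torus with $N\ge j+2$. All estimates below are uniform in $N$.

For $v_j\in\mathcal Q_j$, the first equation of (4.3) can be rewritten as
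$$
\frac1{g_{j+1}}=\frac1{g_j}+b_j+\epsilon_j,\qquad
\epsilon_j=O(\vartheta_j\tilde g_j),\quad D_v\epsilon_j=O(\vartheta_j),\quad D_K\epsilon_j=O(\tilde g_j^{-2}).\tag{4.5}
$$
Since $1/g_0=1/g+O(1)$, it follows from (4.2) that $1/g_j=1/\tilde g_j+O(|\log\tilde g_j|)$. By induction, the recursion never leaves the domain, and the first estimate of (4.4) holds.

*Backward equations.* Write the last equation of (4.3) as $r_{j+1}=L^2r_j+\eta_jg_j+f_j$, where $f_j=O(\vartheta_j\tilde g_j^2)$. Define $\mathcal Ty=(z_j^*,r_j^*)_{j\geq 0}$ by
$$
z_j^*=\sum_{l\ge j}(\theta_lg_l^2-e_l^z),\qquad
r_j^*=-\sum_{l\ge j}L^{-2(l-j+1)}(\eta_lg_l+f_l).\tag{4.6}
$$
By (4.2), $z_j^*-\bar z_j$ and $r_j^*-\bar r_j$ are $O(\vartheta_j\tilde g_j^{3/2})$. Hence $\mathcal T$ maps $\mathcal X$ into itself. Its fixed points are exactly the $y\in\mathcal X$ that solve the last two equations of (4.3) with $z_j\to0$, and they satisfy (4.4).

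*Contraction.* Consider two elements of $\mathcal X$ at distance $D$, and write $[\,\cdot\,]$ for the difference between corresponding quantities. We claim that, for a suitable constant $C_1$,
$$
|[g_j]|\le D\tilde g_j^{3/2},\qquad \|[K_j]\|\le C_1D\,\vartheta_j\tilde g_j^3.\tag{4.7}
$$
At $j=0$, we have $|[g_0]|\le CDg^2$, and $\|[K_0]\|\le2Dg^6$ by Proposition 3.2.

Suppose that (4.7) holds up to scale $j$, so that $|[v_l]|\le CD\tilde g_l$ for $l\le j$. By the mean value theorem and Theorem 4.1,
$$
\|[K_{j+1}]\|\le\tfrac1{16}\|[K_j]\|+CD\,\vartheta_j\tilde g_j^3 .
$$
Since $\vartheta_j\tilde g_j^3\le4\vartheta_{j+1}\tilde g_{j+1}^3$, this advances the second bound if $C_1$ is large. By (4.5),
$$
|[1/g_{j+1}]|\le CD\Big(1+\sum_{l\le j}\vartheta_l\tilde g_l\Big)\le CD\,|\log\tilde g_{j+1}| .
$$
This advances the first bound when $g$ is small, and proves (4.7).

Substitution of (4.7) into (4.6) gives $|[z_j^*]|,|[r_j^*]|\le CD\tilde g_j^{3/2}$. Thus $\mathcal T$ has Lipschitz constant $O(g^{1/2})$, and so it has a unique fixed point. We define $(\nu_0^c,z_0^c)$ to be its initial value $(r_0,z_0)$.

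*Continuity.* Let $m_k^2\to m^2$, and let $y^k$ be the corresponding fixed points. Every subsequence has a further subsequence that converges coordinatewise, to some $y$. Since $\tilde g_j$ is continuous in the mass, $y$ lies in the set $\mathcal X$ for $m^2$. By (4.2) and (4.4), its $z$-component tends to zero.

Define $(g_j,K_j)$ from $y$ by the forward equations. These lie in the open domains $\mathbb D_j$. Proposition 3.2, Theorem 4.1(c) and induction on $j$ show that $(g_j^k,K_j^k)\to(g_j,K_j)$ on each fixed torus. Therefore $y$ solves (4.3), and it is the fixed point for $m^2$. Uniqueness gives convergence of the full sequence. ∎

### 4.3 Derivatives of the flow

From now on, a prime denotes $\partial/\partial\nu_0$ at fixed $m^2$ and $z_0$, evaluated at $(\nu_0^c,z_0^c)$. The domains are open, so on each torus these derivatives exist up to second order. By (2.4),
$$
\frac{\partial}{\partial\mu}=-(1+z_0)\frac{\partial}{\partial\nu_0}.\tag{4.8}
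$$

**Lemma 4.3.** *There is a continuous function $c(m^2)=1+O(g)$ on $[0,\delta]$ such that, for $j<N$,*
$$
r_j'=c(m^2)\,L^{2j}\,(\tilde g_j/g)^{2/5}\big(1+O(\tilde g_j^{1/2})\big),\tag{4.9}
$$
$$
|g_j'|,\ |z_j'|,\ \|K_j'\|=O(\vartheta_j\tilde g_j^2\,r_j'),\qquad
|v_j''|,\ \|K_j''\|=O\big(\vartheta_j\tilde g_j\,(r_j')^2\big).\tag{4.10}
$$

*Proof.* Initially, $v_0'=(0,0,1)$, $v_0''=0$, and $\|K_0'\|,\|K_0''\|\le g^5$.

Let $x_j=|g_j'|+|z_j'|$ and $\omega_j=\vartheta_j\tilde g_j^2r_j'$. Assume inductively that $r_j'>0$, $\|K_j'\|\le C_1\omega_j$ and $x_j\le C_2\omega_j$. For small $g$, this gives $|v_j'|\le2r_j'$. By the chain rule and Theorem 4.1,
$$
\|K_{j+1}'\|\le\tfrac1{16}\|K_j'\|+C\omega_j,\qquad x_{j+1}\le2x_j+C\omega_j+C\|K_j'\|,
$$
with $C$ independent of $C_1,C_2$, and also
$$
r_{j+1}'=L^2r_j'\big(1-\tfrac25b_jg_j+O(\vartheta_j\tilde g_j^2)\big).\tag{4.11}
$$
Thus $\omega_{j+1}\ge\frac14L^2\omega_j$. The induction closes when we choose first $C_1$ and then $C_2$ large, and finally $g$ small.

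For the second derivatives, let $y_j=|g_j''|+|z_j''|$ and $\Omega_j=\vartheta_j\tilde g_j(r_j')^2$. Every term in the chain rule that is quadratic in first derivatives is $O(\Omega_j)$. For example, the terms involving $D_vD_KK_+$ and $D_K^2K_+$ are $O(\tilde g_j^{-1}r_j'\omega_j)$ and $O(\vartheta_j^{-1}\tilde g_j^{-5/2}\omega_j^2)$. Therefore
$$
\begin{aligned}
\|K_{j+1}''\|&\le\tfrac1{16}\|K_j''\|+Cg|v_j''|+C\Omega_j,\\
y_{j+1}&\le y_j+Cg|v_j''|+C\|K_j''\|+C\Omega_j,\\
|r_{j+1}''|&\le L^2|r_j''|+Cy_j+Cg|v_j''|+C\|K_j''\|+C\Omega_j .
\end{aligned}
$$
By (4.11), $\Omega_{j+1}\ge\frac14L^4\Omega_j$. Induction, with constants chosen successively for $K''$, $y$ and $r''$, completes the proof of (4.10).

Finally, let $c_j=L^{-2j}r_j'\,(g/g_j)^{2/5}$. By (4.3),
$$
(g_{j+1}/g_j)^{2/5}=1-\tfrac25b_jg_j+O(\vartheta_j\tilde g_j^2).
$$
With (4.11), this gives $c_{j+1}=c_j(1+O(\vartheta_j\tilde g_j^2))$. Also, $c_0=1+O(g)$. By (4.2), $c_j$ converges to a limit $c(m^2)=1+O(g)$, with error $O(\vartheta_j\tilde g_j)=O(1/(j+1))$ uniformly in $m^2$.

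Each $c_j$ is continuous in $m^2$, by Propositions 3.2 and 4.2 and Theorem 4.1(c). Hence so is the limit. Together with (4.4), this proves (4.9). ∎

## 5. Proof of the main result

Define the continuous function
$$
\mu^*(m^2)=-\frac{\nu_0^c(m^2)+m^2}{1+z_0^c(m^2)}\qquad(m^2\in[0,\delta]).
$$
By (2.4), the flow of Proposition 4.2 describes the Bose–Hubbard model with our fixed $\beta,U$ and with chemical potential $\mu^*(m^2)$. We set $\mathsf Z=1+z_0^c(0)$ and $c=c(0)$.

### 5.1 Infinite-volume limit

Let $u_j=\sum_{l\le j}\delta u_l$, and let $\nu_j$ be the coefficient of $\frac12|\varphi_x|^2$ in $V_j$.

**Proposition 5.1.** *For $m^2\in(0,\delta]$, the limits $\nu_\infty',u_\infty',u_\infty''$ exist. At $\mu=\mu^*(m^2)$, as $N\to\infty$,*
$$
\beta(\chi_N+1)\to\frac{1+z_0^c}{m^2},\qquad
\beta\,\partial_\mu\chi_N\to\frac{(1+z_0^c)^2}{m^4}\,\nu_\infty',\tag{5.1}
$$
$$
\beta\rho_N\to(1+z_0^c)\,u_\infty',\qquad
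\beta\,\partial_\mu\rho_N\to-(1+z_0^c)^2\,u_\infty''.\tag{5.2}
$$
*The convergence is uniform on compact subsets of $(0,\delta]$. Moreover, $\nu_\infty'>0$, and as $m^2\downarrow0$,*
$$
\nu_\infty'\sim c\,(\mathsf bg\log m^{-2})^{-2/5},\qquad
-u_\infty''\sim\frac{c^2}{2g}\,(\mathsf bg\log m^{-2})^{1/5}.\tag{5.3}
$$

*Proof.* Take $N$ large enough that $m^2\ge\delta L^{-2(N-1)}$. For $j<N$, we have $V_j=T_j^{-1}v_j$. By Proposition 4.2 and Lemma 4.3, the derivatives in $\nu_0$ of order $k=0,1,2$ satisfy
$$
|V_j^{(k)}|=O(L^{2kj}),\qquad \|K_j^{(k)}\|=O(\vartheta_jL^{2kj}).\tag{5.4}
$$
Theorem 4.1(a), with (4.10) at scale $N-1$, extends (5.4) to $j=N$. It also shows that, for every $j<N$,
$$
\nu_{j+1}'-\nu_j',\quad \delta u_{j+1}',\quad \delta u_{j+1}''\ =\ O(\vartheta_j).
$$
Only the last step depends on $N$, and $\sum_j\vartheta_j$ converges uniformly for $m^2$ bounded away from zero. Hence $\nu_N',u_N',u_N''$ converge, with the stated uniformity.

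Iteration of Theorem 4.1, starting from (3.2), gives
$$
Z_N=e^{-u_N|\Lambda|}\big(e^{-V_N(\Lambda)}+\mathcal E\big),\qquad \mathcal E=e^{-V_N(\Lambda)}W_N+K_N.\tag{5.5}
$$
By (5.4) and Theorem 4.1(d), $\|\mathcal E^{(k)}\|_{T_0}=O(\vartheta_NL^{2kN})$ for $k\le2$. We also have
$$
\frac{D^2Z_N(0;\mathbf 1,\mathbf 1)}{|\Lambda|\,Z_N(0)}=\frac{-\nu_N+L^{-4N}D^2\mathcal E(0;\mathbf 1,\mathbf 1)}{1+\mathcal E(0)},
$$
where $\nu_N=O(L^{-2N})$ and $\|\mathbf 1\|_{\Phi_N}=O(L^N)$. This expression is $O(L^{-2N})$, and its derivative is $-\nu_N'+O(\vartheta_N)$. Now (5.1) follows from (2.6) and (4.8).

Similarly, the first two derivatives of $L^{-4N}\log(1+\mathcal E(0))$ are $O(\vartheta_N)$. Since $\beta\rho_N=|\Lambda|^{-1}\partial_\mu\log\Xi_N$, we obtain (5.2) from (2.5) and (5.5).

The form of $T_j$ gives $\nu_j'=L^{-2j}r_j'(1+O(\tilde g_j))$. By (4.9),
$$
\nu_\infty'=c(m^2)\,(\tilde g_\infty/g)^{2/5}\big(1+O(\tilde g_\infty^{1/2})\big)>0 .
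$$
With (4.1), this proves the first formula in (5.3).

For the second formula, Theorem 4.1(b) and Lemma 4.3 give
$$
-\delta u_{j+1}''=\Big(\frac{b_j}{10}+O(\vartheta_j\tilde g_j)\Big)(L^{-2j}r_j')^2
=\frac{c(m^2)^2}{10\,g^{4/5}}\,b_j\tilde g_j^{4/5}+O\big(g^{-4/5}\vartheta_j\tilde g_j^{13/10}\big).
$$
By (4.2), the sum of the error terms is bounded uniformly in $m^2$. Since $b_j=\tilde g_{j+1}^{-1}-\tilde g_j^{-1}$ is bounded, comparison with $\int t^{-4/5}dt$ gives
$$
\sum_jb_j\tilde g_j^{4/5}=5\,\tilde g_\infty^{-1/5}+O(g^{-1/5}).
$$
Another use of (4.1) completes the proof. ∎

### 5.2 The critical point, susceptibility and compressibility

The set $\mathcal J=\mu^*((0,\delta])$ is an interval. It is the increasing union of the compact intervals $\mu^*([m_1^2,\delta])$. On each of these, $\chi_N$, $\rho_N$ and their $\mu$-derivatives converge uniformly, by Proposition 5.1. Hence $\chi$ and $\rho$ are $C^1$ on $\mathcal J$, their derivatives are the limits in (5.1)–(5.2), and $\chi$ is strictly increasing.

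As $m^2\downarrow0$, we have $\chi(\mu^*(m^2))\to\infty$ and $\mu^*(m^2)\to\mu^*(0)$. Since $\chi$ is increasing and finite on $\mathcal J$, it follows that $\mu^*(0)=\sup\mathcal J\notin\mathcal J$. In particular, $\mathcal J\supset[\mu^*(\delta),\mu^*(0))$, and $m^2\to0$ whenever $\mu^*(m^2)\to\mu^*(0)$.

For small $g$ we have $\mu^*(\delta)<0$, because $\nu_0^c=O(g)$. By Lemma 1.1 and the uniform convergence, $\chi_N$ is bounded on $(-\infty,\mu]$, uniformly in $N$, for every $\mu<\mu^*(0)$. This fails for $\mu\ge\mu^*(0)$. By (1.1),
$$
\mu_c=\mu^*(0).
$$
At $m^2=0$, we use (4.6), the formula for $\eta_l$, and the bound $|g_l-g|=O((l+1)g^2)$ to get
$$
\nu_0^c=-4g\sum_{l\ge1}\mathsf C_l(0,0)+O(g^2)=-4\mathsf Gg+O(g^2).
$$
This gives the stated value of $\mu_c$.

*Proof of Theorem 1.2(i), (ii).* Let $\mathsf F=1/(\beta(\chi+1))$. By (5.1), $\mathsf F=m^2/(1+z_0^c)$ and $d\mathsf F/d\mu=-\nu_\infty'$. By (5.3), as $\mu\uparrow\mu_c$,
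$$
-\frac{d\mathsf F}{d\mu}\sim c\,(\mathsf bg\log\mathsf F^{-1})^{-2/5}.
$$
Since $\mathsf F\to0$ at $\mu_c$, integration gives
$$
\varepsilon=\mu_c-\mu\sim c^{-1}\,\mathsf F\,(\mathsf bg\log\mathsf F^{-1})^{2/5}.
$$
Consequently $\log\varepsilon^{-1}\sim\log\mathsf F^{-1}\sim\log m^{-2}$, and (i) holds with $\mathsf A=1/c$. Part (ii) now follows from (5.2), (5.3) and $2\beta g=U$, with $\mathsf B=\mathsf Z^2c^2$. ∎

### 5.3 The scaling limit

*Proof of Theorem 1.2(iii).* Let $\mathsf m_*^2=\delta L^2$, and choose $m_N^2$ with $\mu^*(m_N^2)=\mu_N$. By (5.1) and the hypothesis, $L^{2N}m_N^2\to\mathsf m^2$. Thus Theorem 4.1 applies at all scales when $N$ is large. Also $j_m=N+O(1)$, so $\tilde g_N\to0$. By Theorem 4.1(a), $|V_N|$ and $\|K_N\|_{\mathcal W_N}$ tend to zero.

Let $h$ be an $\mathbb R^2$-valued trigonometric polynomial on the unit torus $\mathbb T^4$, and set $f_x=L^{-3N}h(x/L^N)$. Diagonalising $\mathsf C$ in the Fourier basis gives
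$$
\|\mathsf Cf\|_{\Phi_N}=O(1),\qquad (f,\mathsf Cf)\to\big(h,(-\Delta_{\mathbb T^4}+\mathsf m^2)^{-1}h\big).
$$
By Theorem 4.1(d), the values of $V_N(\Lambda)$, $W_N$ and $K_N$ at the fields $0$ and $\mathsf Cf$ all tend to zero. By (5.5), $Z_N(\mathsf Cf)/Z_N(0)\to1$. Hence (2.5) gives
$$
\mathbf E\,e^{(f,\varphi)}\to\exp\Big(\tfrac12\big(h,(-\Delta_{\mathbb T^4}+\mathsf m^2)^{-1}h\big)\Big).
$$

Convergence of these Laplace transforms for every $h$ implies convergence of all joint moments of the variables
$$
L^{-3N}\sum_xe^{-ik\cdot x/L^N}\phi_x\qquad(k\in2\pi\mathbb Z^4).
$$
By (2.4), the limits are the moments of independent centred complex Gaussian variables with variances $\mathsf Z/(|k|^2+\mathsf m^2)$. With (2.1) and Wick's rule, this proves the formula in (iii) with the annihilation operators placed on the left.

Each commutator needed to restore normal order produces a moment of lower degree multiplied by $\beta L^{-2N}$. These terms vanish in the limit, and the proof is complete. ∎
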